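\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Expect}{\mathbf{E}}
\newcommand{\Comass}{\mathbf{L}}
\newcommand*\dif{\mathop{}\!\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cpt}{\mathrm{cpt}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

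\title{Uniqueness of tight forms, and Lipschitz calibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{tight forms, $\infty$-Laplacian, calibrations, laminations, minimal graphs}

\begin{document}
\begin{abstract}
Backus showed that on a closed Riemannian $d$-manifold, the $p$-harmonic representatives of a class in $H^{d-1}$ have weak subsequential limits as $p\to\infty$. These limits, called tight forms, are measurable calibrations of area-minimizing laminations.
We prove that the whole family converges strongly, so that each class has exactly one tight form, and that this form obeys the maximum principle which Backus conjectured.
His conjecture that the conjugate cohomology classes converge is false.
We also prove that for $d\leq 7$, every class has a Lipschitz representative of least $L^\infty$ norm.
This cannot be improved to $C^1$, and for $d\geq 8$ we identify the exact set, of dimension at most $d-8$, on which continuity must fail.
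\end{abstract}

\maketitle

\section{Introduction}
\subsection{The \texorpdfstring{$L^\infty$}{L-infinity} problem for closed forms}
The continuous max flow problem asks for the smallest representative of a cohomology class.
Given a smooth closed connected oriented Riemannian manifold $M$ of dimension $d\geq 2$ and a nonzero $\rho\in H^{d-1}(M,\RR)$, one seeks a closed form in $\rho$ whose $L^\infty$ norm attains the infimum $\Comass(\rho)$.
Measurable solutions exist by work of Federer \cite{Fed74}, but usually there are many.

Following the work of Daskalopoulos and Uhlenbeck on surfaces \cite{DU20}, Backus \cite{Bac24a} selected solutions by approximation.
Let $F_p$ be the \emph{$p$-tight} representative of $\rho$, that is, the solution of
$$\dif F_p=0,\qquad \dif^*(|F_p|^{p-2}F_p)=0.$$
A \emph{tight form} is a weak limit of $F_p$ along some sequence $p\to\infty$.
Backus proved that tight forms $F$ exist, that $\|F\|_{L^\infty}=\Comass(\rho)$, and that there is a nonconstant equivariant function $u$ of least gradient on the universal cover $\tilde M$ with
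\begin{equation}\label{duality}
\dif u\wedge F=\Comass(\rho)\,|\dif u|
\end{equation}
\cite[Theorem 1.1]{Bac24a}.
This leaves open whether $F$ depends on the sequence, and it says nothing about $F$ where $|F|<\Comass(\rho)$.
Our first theorem addresses both points. We write
$$|F|^*(x):=\lim_{r\to0}\|F\|_{L^\infty(B(x,r))},$$
which is an upper semicontinuous function.

\begin{theorem}\label{tight theorem}
The class $\rho$ contains exactly one tight form $F$, and as $p\to\infty$, $F_p\to F$ strongly in $L^r$ for every $r<\infty$. Moreover:
\begin{enumerate}
\item $|F|\in W^{1,2}(M)$, and almost everywhere $|F|=|F|^*$ and $\dif|F|\wedge\star F=0$.
\item For every $x\in\tilde M$ with $|F|^*(x)>0$, there is $v\in BV_\loc(\tilde M)$ such that $x\in\supp\dif v$ and
$$\dif v\wedge F\geq |F|^*(x)\,|\dif v|.$$
\item If $U\subset M$ is a nonempty open set on which $\rho$ restricts to zero, in particular if $H_{d-1}(U,\RR)=0$, then
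$$\max_{\overline U}|F|^*=\max_{\partial U}|F|^*.$$
\item If $U\subseteq M$ is open and $H$ is an exact $L^\infty$ form with compact support in $U$, then
$$\|F\|_{L^\infty(U)}\leq\|F+H\|_{L^\infty(U)}.$$
\end{enumerate}
\end{theorem}

Part (3) proves \cite[Conjecture 1.3]{Bac24a}. Backus obtained this maximum principle for $C^1$ solutions of the formal limit equations, and he derived the equation in part (1) assuming that $F_p$ converges in $C^1$.
Part (2) is a version of (\ref{duality}) at every point. It takes the place of the increasing slope estimate of Crandall, Evans, and Gariepy \cite{CEG01}.

When $d=2$, a tight form is locally the derivative of an $\infty$-harmonic function, and much more has been known.
Jensen proved uniqueness for the Dirichlet problem \cite{Jen93}.
In the plane, Koch, Zhang, and Zhou proved Sobolev regularity of the norm of the gradient \cite{KZZ19}, and Xu recently proved $C^{1,1/3}$ regularity and $C^1$ convergence of the $p$-harmonic approximations \cite{Xu26}.
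These works rely on a scalar potential, which $F$ lacks when $d\geq3$.
We instead follow the integral curves of the difference of two tight forms.
Where the larger of the two norms peaks, such a curve crosses a level set of a conjugate function and cannot cross back, which we play off against recurrence.
The model for this argument is the uniqueness of tight extensions on finite graphs \cite{SS12}.
To carry it out we use random curves in the manner of Smirnov \cite{Smi93} and Ambrosio \cite{Amb04}, and a variant of the change of variables by which Moser \cite{Mos07} and Xu \cite{Xu26} pass from the $q$-Laplacian to inverse mean curvature flow.

Backus also conjectured that the classes $\alpha_p\in H^1(M,\RR)$ of the conjugate forms $(-1)^{d-1}|F_p|^{p-2}\star F_p$ converge \cite[Conjecture 1.7]{Bac24a}.
These classes must be normalized, and we do so as in his construction of $u$.

\begin{theorem}\label{conjugate theorem}
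For every $d\geq2$, there are $M$ and $\rho$ such that the classes $\alpha_p/\int_M|F_p|^p$ have two linearly independent limit points as $p\to\infty$.
\end{theorem}

By contrast, Daskalopoulos and Uhlenbeck have announced convergence on hyperbolic surfaces when the relevant lamination has only closed leaves; see \cite[\S1]{Bac24b}.

\subsection{Regularity of calibrations}
Suppose that $\Comass(\rho)=1$, so that the minimizers in $\rho$ are \emph{calibrations}.
For $d\leq7$, Bangert and Cui \cite{BC17} showed that a continuous minimizer calibrates a measured lamination.
Backus removed the hypothesis of continuity, remarking that a continuous minimizer is unlikely to exist in general \cite[\S1.2]{Bac24a}.
He later constructed the \emph{canonical lamination} $\lambda_\rho$, which consists of the complete hypersurfaces calibrated by every calibration in $\rho$ \cite{Bac24b}.
It turns out that continuity can always be achieved.

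\begin{theorem}\label{Lipschitz theorem}
Suppose that $d\leq7$ and $\Comass(\rho)=1$.
Then $\rho$ contains a Lipschitz calibration $G$, whose Lipschitz constant is bounded in terms of $M$ alone.
Furthermore $\{|G|=1\}=\supp\lambda_\rho$, and $G$ is smooth away from this set.
\end{theorem}

By the Hahn--Banach theorem, it follows that every closed codimension-$1$ current which minimizes mass in its real homology class has a Lipschitz calibration when $d\leq7$.
For $d=2$, the existence of a Lipschitz minimizer belongs to weak KAM theory and is due to Bernard \cite{Ber07}, who built on work of Fathi and Siconolfi \cite{FS04}.
Prescribing the set $\{|G|=1\}$ is analogous to a theorem of Gu\'eritaud and Kassel on the stretch locus of optimal Lipschitz maps \cite{GK17}.

Theorem \ref{Lipschitz theorem} has an extension to all dimensions.
Let $\mathcal P(\rho)$ be the family of sets $P\subseteq\tilde M$ of locally finite perimeter such that $\dif 1_P\wedge F=|\dif 1_P|$ for every calibration $F\in\rho$.
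Let $\Lambda(\rho)\subseteq M$ be the projection of the union of their boundaries, and let $S(\rho)\subseteq\Lambda(\rho)$ be the projection of the union of the singular sets of these boundaries.

\begin{theorem}\label{all dimensions}
Suppose that $d\geq2$ and $\Comass(\rho)=1$.
There is a unique calibration $G\in\rho$ which maximizes $\int_M\sqrt{1-|G|^2}$. The sets $\Lambda(\rho)$ and $S(\rho)$ are closed, and:
\begin{enumerate}
\item $G$ is smooth and $|G|<1$ on $M\setminus\Lambda(\rho)$, while $|G|^*=1$ on $\Lambda(\rho)$.
\item $G$ is locally Lipschitz on $M\setminus S(\rho)$.
\item No point of $S(\rho)$ is a Lebesgue point of any calibration in $\rho$.
\item $S(\rho)$ is empty if $d\leq7$, and has Hausdorff dimension at most $d-8$ otherwise.
\end{enumerate}
In particular, $\rho$ contains a continuous calibration iff it contains a Lipschitz one, iff $S(\rho)=\emptyset$.
\end{theorem}

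These results are optimal: in every dimension there is a class with no $C^1$ calibration, and for every $d\geq8$ there is a class with $\dim S(\rho)=d-8$ (\S\ref{examples}).
The obstruction in part (3) was observed by Auer and Bangert \cite[\S4]{AB06}; see also Zhang \cite{Zha25}. Our contribution is that it is the only obstruction.

The proof replaces the $q$-Laplacian by the minimal surface equation.
The vertical translates of a minimal graph foliate $\tilde M\times\RR$, and Solomon's observation \cite{Sol86} that the Harnack inequality controls the normal field of a minimal foliation then bounds the derivative of the flux, however steep the graph is.
The degeneration of graphs to vertical cylinders goes back to Jenkins and Serrin \cite{JS66} and Miranda \cite{Mir77}.
Part (4) adapts an argument of Chodosh, Mantoulidis, and Schulze \cite{CMS24}.

The form $G$ differs from the tight form in general, because the latter need not be Lipschitz (Example \ref{tight not Lipschitz}).
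We have not been able to decide whether the tight form is continuous when $3\leq d\leq7$.

\subsection{Outline of the paper}
In \S\ref{prelims}, we fix notation and state the results on minimal hypersurfaces that we need.

In \S\ref{local theory}, we prove parts (1)--(4) of Theorem \ref{tight theorem} for an arbitrary tight form.

In \S\ref{uniqueness}, we prove uniqueness, and then construct the example of Theorem \ref{conjugate theorem}.

In \S\ref{calibrations}, which is independent of \S\ref{local theory} and \S\ref{uniqueness}, we prove Theorems \ref{Lipschitz theorem} and \ref{all dimensions} and show that they are sharp.

Appendix \ref{appendix} contains a lemma from ergodic theory.

\section{Preliminaries}\label{prelims}
\subsection{Notation}
Objects on $M$ are lifted to $\tilde M$ without comment, and functions are integrated against the Riemannian measure.
We identify a $(d-1)$-form $F$ with the vector field whose contraction with $\star1$ is $F$.
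Thus closed forms are divergence-free fields, the $1$-form dual to $F$ is $F^\flat=(-1)^{d-1}\star F$, and $\omega\wedge F=(\omega\cdot F)\star1$ for every $1$-form $\omega$.
Our theorems are invariant under scaling of $\rho$, so we always assume that $\Comass(\rho)=1$.

\subsection{Anzellotti's pairing}
If $F\in L^\infty$ is closed and $v\in BV_\loc$, the formula
$$\int\chi\dif v\wedge F:=-\int v\dif\chi\wedge F$$
defines a Radon measure $\dif v\wedge F$, whose total variation is at most $|F|^*|\dif v|$ \cite{Anz83}.
For $0\leq v\leq1$ and $b>0$, the inequality $\dif v\wedge F\geq b|\dif v|$ gives a local bound on $v$ in $BV$.
By lower semicontinuity, it is preserved when $v$ converges in $L^1_\loc$, $F$ converges weakly in $L^2_\loc$, and the metric converges smoothly.

\begin{lemma}\label{blowup}
Let $x$ be a Lebesgue point of a closed form $F\in L^\infty$, and let $b>0$ with $b\geq|F(x)|$.
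Suppose that $0\leq v\leq1$, that $\dif v\wedge F\geq b|\dif v|$, and that $\{v=0\}$ and $\{v=1\}$ have positive lower density at $x$.
Then $|F(x)|=b$, and as $r\to0$, the functions $y\mapsto v(\exp_x(ry))$ converge in $L^1_\loc$ to the indicator function of $\{y\cdot F(x)>0\}$.
\end{lemma}
\begin{proof}
The rescalings of $F$ converge to the constant form $F(x)$.
So the rescalings of $v$ are precompact, and each limit $v_0$ satisfies $\dif v_0\wedge F(x)\geq b|\dif v_0|$.
In every ball about the origin, $v_0$ takes each of the values $0$ and $1$ on a set of positive measure.
Hence $\dif v_0\neq0$, which forces $|F(x)|=b$ and makes $v_0$ a nondecreasing function of $y\cdot F(x)$.
These properties determine $v_0$.
\end{proof}

\subsection{\texorpdfstring{$p$-tight}{p-tight} forms and their conjugates}
Let $p\geq2$ and $1/p+1/q=1$.
The form $F_p$ is the unique minimizer of the $L^p$ norm in $\rho$, so
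\begin{equation}\label{Lp bound}
\|F_p\|_{L^p}\leq\vol(M)^{1/p}.
\end{equation}
In particular every tight form satisfies $|F|\leq1$.
The $1$-form $\omega_p:=|F_p|^{p-2}F_p^\flat$ is closed, with class $\alpha_p$.
Its primitive $u_p$ on $\tilde M$ satisfies $u_p(gx)=u_p(x)+\alpha_p(g)$ for $g\in\pi_1(M)$.
Since $u_p$ is $q$-harmonic, it is $C^1$ \cite{Tol84}, and so $F_p$ is continuous.

\subsection{Perimeter-minimizing sets}
For a set $P$ of locally finite perimeter, $\partial P$ denotes the support of $\dif1_P$.
A \emph{minimizer} is a set which minimizes perimeter under compactly supported perturbations.
A calibration $F$ \emph{calibrates} $P$ if $\dif1_P\wedge F=|\dif1_P|$, and in that case $P$ is a minimizer.
We use the following known results.

\begin{theorem}\label{known}
One has:
\begin{enumerate}
\item \cite{Giu84,Sim83} A minimizer and its complement have positive lower density at each boundary point.
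Every sequence of minimizers, for smoothly converging metrics, subconverges in $L^1_\loc$ to a minimizer.
The boundaries converge locally in the Hausdorff sense, and smoothly near regular points of the limit; their densities are upper semicontinuous.
A boundary point is regular if some tangent cone is a half-space.
The spine (the space of translation symmetries) of a singular minimizing cone in $\RR^n$ has dimension at most $n-8$, and there is no such cone if $n\leq7$.
\item \cite{Sim87} If $P\subseteq Q$ are minimizers in a Riemannian manifold and $z\in\partial P\cap\partial Q$, then $P=Q$ near $z$.
\item \cite[Proposition 3.3]{CMS23} Let $C\subset\RR^n$ be a singular minimizing cone, and let $Q\subset\RR^n$ be a minimizer whose boundary does not cross $\partial C$ at any point where both are regular.
If the density of $\partial Q$ at $y$ is at least that of $\partial C$ at $0$, then $y$ lies in the spine of $C$.
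\item \cite{Spr07} If $u$ solves the minimal surface equation on a small ball $B(x,r)\subset\tilde M$, then $|\dif u(x)|$ is bounded in terms of $M$, $r$, and $\osc_{B(x,r)}u$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{no crossing}
If $P$ and $Q$ are calibrated by the same form $F$, and $z\in\partial P\cap\partial Q$, then $P=Q$ near $z$.
\end{lemma}
\begin{proof}
We have
$$|\dif1_{P\cap Q}|+|\dif1_{P\cup Q}|\leq|\dif1_P|+|\dif1_Q|=(\dif1_{P\cap Q}+\dif1_{P\cup Q})\wedge F,$$
so $F$ calibrates $P\cap Q$ and $P\cup Q$.
If $z$ is on the boundary of either set, we apply Theorem \ref{known}(2) twice.
Otherwise $Q$ is the complement of $P$ near $z$, and then $F$ cannot calibrate both.
\end{proof}

\section{Local theory of tight forms}\label{local theory}
In this section, $F$ is the weak limit of $F_j:=F_{p_j}$ along some sequence $p_j\to\infty$. We abbreviate $u_{p_j},\omega_{p_j},\alpha_{p_j}$ to $u_j,\omega_j,\alpha_j$.

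\subsection{Truncations of the conjugate functions}
The function $u_j$ varies on the scale $b^{p_j}$ in the region where $|F_j|\approx b$.
We study one such scale at a time.

\begin{lemma}\label{truncation}
Let $c_j\in\RR$ and $h_j>0$, and suppose that $h_j^{1/p_j}\to b\in(0,\infty)$. Then:
\begin{enumerate}
\item The functions $v_j:=\min(1,(u_j-c_j)_+/h_j)$ are bounded in $BV_\loc(\tilde M)$, and each of their $L^1_\loc$ limits satisfies $\dif v\wedge F\geq b|\dif v|$.
\item There is $\delta=\delta(M,b)>0$ such that for every ball $B$ of radius $r\leq\delta$ and all large $j$,
$$\vol(B\cap\{u_j>c_j\})\leq\delta\,\vol(B)\quad\Longrightarrow\quad u_j\leq c_j+h_j\text{ on }\tfrac12B.$$
The same holds for $-u_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $0<b'<b$, so that $\varepsilon_j:=(b')^{p_j-1}/h_j\to0$.
Let $w=\phi(u_j)$, where $0\leq\phi\leq1$ and $0\leq\phi'\leq K/h_j$.
Then $\dif w\cdot F_j=|\dif w||F_j|$, and $|\dif w|\leq K\varepsilon_j$ wherever $|F_j|\leq b'$.
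Since $F_j$ is closed, every test function $\chi\geq0$ satisfies
\begin{equation}\label{Caccioppoli}
b'\int\chi|\dif w|\leq-\int w\dif\chi\wedge F_j+b'K\varepsilon_j\int_{\{w>0\}}\chi.
\end{equation}
Taking $w=v_j$, then $j\to\infty$, and then $b'\to b$, we get (1).

For (2) we use De Giorgi's iteration, with $b'=b/2$.
By (\ref{Lp bound}), the average of $|F_j|^{2d}$ over $B$ is at most $2$ for large $j$.
Put
$$k_i:=c_j+(1-2^{-i})h_j,\qquad B_i:=\tfrac12(1+2^{-i})B,\qquad a_i:=\frac{\vol(B_i\cap\{u_j>k_i\})}{\vol(B)}.$$
Let $w:=\min(1,(u_j-k_i)_+/(k_{i+1}-k_i))$, so that $K=2^{i+1}$.
Let $\chi$ be a cutoff supported in $B_i$, equal to $1$ on $B_{i+1}$, with $|\dif\chi|\leq C2^i/r$.
By the Sobolev inequality, (\ref{Caccioppoli}), and H\"older's inequality,
$$r^{d-1}a_{i+1}^{1-1/d}\leq C\int|\dif(\chi w)|\leq\frac{C2^i}r\int_{B_i\cap\{u_j>k_i\}}(1+|F_j|)\leq C2^ir^{d-1}a_i^{1-1/(2d)},$$
where $C=C(M,b)$.
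So $a_{i+1}\leq C4^ia_i^{1+1/(2d-2)}$, and $a_i\to0$ if $a_0$ is small enough in terms of $C$ and $d$.
\end{proof}

\begin{proposition}\label{oscillation}
For every compact $K\subset\tilde M$,
\begin{equation}\label{energy estimate}
\limsup_{j\to\infty}\|F_j\|_{L^{p_j}(K)}\leq\max_K|F|^*,
\end{equation}
and if $K$ is also connected,
\begin{equation}\label{oscillation estimate}
\limsup_{j\to\infty}\,(\osc_Ku_j)^{1/p_j}\leq\max_K|F|^*.
\end{equation}
Furthermore, if $b:=|F|^*(x)>0$, then along a subsequence there are $c_j,h_j$ as in Lemma \ref{truncation} for which $v_j\to v$, and both $\{v=0\}$ and $\{v=1\}$ have positive lower density at $x$.
\end{proposition}
\begin{proof}
Define
$$\mu(x):=\lim_{r\to0}\limsup_{j\to\infty}\,(\osc_{B(x,r)}u_j)^{1/p_j},$$
and let $b\in(0,\mu(x)]$ be finite.
By diagonalization we find a subsequence, radii $r_j\to0$, and $h_j$ such that $h_j^{1/p_j}\to b$ and $\osc_{B(x,r_j)}u_j>5h_j$.
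Set $c_j:=\inf_{B(x,r_j)}u_j+2h_j$.
Then $u_j$ takes values above $c_j+3h_j$ and below $c_j-h_j$ in $B(x,r_j)$.
By Lemma \ref{truncation}(2), for each small $r$ and all large $j$, each of the sets $\{v_j=0\}$ and $\{v_j=1\}$ fills at least a fraction $\delta$ of $B(x,r)$.
The same is then true for a limit $v$, so $x\in\supp\dif v$.
Since $b|\dif v|\leq\dif v\wedge F\leq|F|^*|\dif v|$, upper semicontinuity gives $|F|^*(x)\geq b$.
Thus $\mu\leq|F|^*$, and (\ref{oscillation estimate}) follows by covering $K$ with finitely many small balls.

Next let $\chi$ be a cutoff between $B(x,r)$ and $B(x,2r)$. Then
$$\int\chi|F_j|^{p_j}=\int\chi\dif u_j\wedge F_j=-\int(u_j-u_j(x))\dif\chi\wedge F_j\leq C_r\osc_{B(x,2r)}u_j.$$
Covering $K$ again, we obtain (\ref{energy estimate}).
Since $\|F\|_{L^\infty(B)}\leq\liminf\|F_j\|_{L^{p_j}(B)}$ for every ball $B$, we also obtain $|F|^*\leq\mu$.
So we may take $b=|F|^*(x)$ in the first paragraph.
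\end{proof}

This proves Theorem \ref{tight theorem}(2).
Note that the proposition applies equally to any subsequence of $(p_j)$.

\begin{corollary}\label{strong}
We have $|F|=|F|^*$ at every Lebesgue point of $F$, and $F_j\to F$ strongly in $L^r$ for every $r<\infty$.
\end{corollary}
\begin{proof}
The first claim follows from Lemma \ref{blowup}, applied to the function $v$ of Proposition \ref{oscillation}.
If $\psi\geq|F|^*$ is continuous, we partition $M$ into small pieces and use (\ref{energy estimate}) and H\"older's inequality on each piece, to get $\limsup\|F_j\|_{L^r}\leq\|\psi\|_{L^r}$.
The infimum of the right-hand side over $\psi$ is $\||F|^*\|_{L^r}=\|F\|_{L^r}$.
For $1<r<\infty$, uniform convexity now upgrades weak convergence to strong convergence.
\end{proof}

\begin{corollary}\label{separation}
Let $x\in\tilde M$ be a Lebesgue point of $F$, and let $\gamma$ be a curve with $\gamma(0)=x$ and $\dot\gamma(0)\cdot F(x)>0$.
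For all small $r>0$, there are balls $B^\pm$ about $\gamma(\pm r)$ such that along a subsequence,
$$\inf_{B^+}u_j-\sup_{B^-}u_j\geq h_j/3,\qquad h_j^{1/p_j}\to|F(x)|.$$
\end{corollary}
\begin{proof}
Take $c_j,h_j,v$ from Proposition \ref{oscillation}, and let $B^\pm:=B(\gamma(\pm r),\kappa r)$ for a small constant $\kappa$.
By Lemma \ref{blowup}, if $r$ is small then the averages of $v$ over $2B^-$ and of $1-v$ over $2B^+$ are less than $\delta/6$.
The same holds for $v_j$ if $j$ is large.
Chebyshev's inequality and Lemma \ref{truncation}(2), with $h_j/6$ in place of $h_j$, give $u_j\leq c_j+h_j/3$ on $B^-$ and $u_j\geq c_j+2h_j/3$ on $B^+$.
\end{proof}

\subsection{The maximum principle}
\begin{lemma}\label{comparison}
Let $U\subseteq M$ be open, and suppose that $|F|^*<b$ on $U\setminus K$ for a compact $K\subseteq U$.
If $F=G+\dif A$ on $U$, where $|G|\leq b$ and $A$ is continuous, then $|F|\leq b$ almost everywhere on $U$.
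\end{lemma}
\begin{proof}
By Hodge theory, $F_j-F=\dif A_j$ with $A_j$ bounded in $W^{1,2d}$, and hence in $C^0$.
Choose a cutoff $\chi\in C^\infty_\cpt(U)$ which equals $1$ near $K$.
Since $\omega_j$ is closed, an integration by parts gives
$$\int\chi|F_j|^{p_j}=\int\chi\omega_j\wedge(G+\dif(A+A_j))\leq b\int\chi|F_j|^{p_j-1}+C\int_{\supp\dif\chi}|F_j|^{p_j-1}.$$
The last term is $O(b^{p_j})$ by (\ref{energy estimate}).
Using Young's inequality $bt^{p-1}\leq(1-1/p)t^p+b^p/p$, we conclude that $\int\chi|F_j|^{p_j}\leq Cp_jb^{p_j}$.
So $|F|\leq b$ almost everywhere on $\{\chi=1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tight theorem}(3) and (4)]
By Hodge theory, an exact $L^\infty$ form on $M$ has a continuous primitive.
For (3), $F$ is the sum of such a form and a smooth form which is exact on $U$.
So for any $b>\max_{\partial U}|F|^*$, Lemma \ref{comparison} applies with $G=0$ and $K=U\cap\{|F|^*\geq b\}$.
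For (4), it applies with any $b>\|F+H\|_{L^\infty(U)}$, with $G=F+H$ and $K=\supp H$.
\end{proof}

\subsection{A Sobolev estimate}
The next estimate comes from a divergence identity, as does the planar estimate of \cite{KZZ19}.

\begin{proposition}\label{Sobolev}
There is $C=C(M)$ such that for every $p\geq2$,
$$\big\|\dif|F_p|\big\|_{L^2}\leq C,\qquad\big\|\dif|F_p|\wedge F_p^\flat\big\|_{L^1}\leq C(p-1)^{-1/2}.$$
\end{proposition}
\begin{proof}
Let $\omega$ minimize $\int(\varepsilon^2+|\omega|^2)^{q/2}$ in the class $\alpha_p$.
By \cite{Tol84} and Schauder theory, $\omega$ is smooth, and $X:=(\varepsilon^2+|\omega|^2)^{(q-2)/2}\omega^\sharp$ is divergence-free.
As $\varepsilon\to0$, uniform convexity gives $\omega\to\omega_p$ in $L^q$, and so $X\to F_p$ in $L^p$.
Integrating the divergence of $\nabla_XX$, we get
\begin{equation}\label{Bochner}
\int_M\tr(\nabla X\circ\nabla X)=-\int_M\Ric(X,X)\leq C\int_M|X|^2.
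\end{equation}
We can write $\nabla X=DS$, where $S=\nabla\omega$ is symmetric and $D$ is positive definite, so the integrand on the left is nonnegative.
Where $\omega\neq0$, choose an orthonormal frame with $e_1=X/|X|$.
Then $D=\mathrm{diag}(\lambda_1,\lambda_2,\dots,\lambda_2)$, with
$$\frac{\lambda_1}{\lambda_2}=\frac{\varepsilon^2+(q-1)|\omega|^2}{\varepsilon^2+|\omega|^2}\leq1,$$
and $e_k|X|=\lambda_1S_{1k}$. Therefore
$$\tr(DSDS)=\sum_{i,k}D_{ii}D_{kk}S_{ik}^2\geq(e_1|X|)^2+\frac{\lambda_2}{\lambda_1}\sum_{k\geq2}(e_k|X|)^2.$$
Together with (\ref{Bochner}) and (\ref{Lp bound}), this bounds $\dif|X|$ in $L^2$ for small $\varepsilon$.
By the Cauchy--Schwarz inequality, it also gives
$$\big\|\dif|X|\wedge X^\flat\big\|_{L^1}^2\leq C\int_M\frac{\lambda_1}{\lambda_2}|X|^2.$$
As $\varepsilon\to0$, the last integral tends to $(q-1)\int|F_p|^2$, and $q-1=(p-1)^{-1}$.
Both estimates now follow by lower semicontinuity.
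\end{proof}

By Corollary \ref{strong}, $F_j\to F$ strongly and $\dif|F_j|\to\dif|F|$ weakly in $L^2$.
This completes the proof of Theorem \ref{tight theorem}(1).

\section{Uniqueness of tight forms}\label{uniqueness}
Let $F$ and $F'$ be tight forms in $\rho$, obtained along sequences $(p_j)$ and $(p_j')$, and put $Z:=F-F'$.
We shall show that $Z=0$. In view of Corollary \ref{strong}, this will finish the proof of Theorem \ref{tight theorem}.

The substitution $(F,F')\mapsto(-F',-F)$ preserves $Z$.
So each statement below about $F$ and $u_j$ has a \emph{mirror statement} about $-F'$ and $-u_j'$, and we use primes for the objects appearing in it.

\subsection{Random integral curves}
Using the heat semigroup on forms, choose smooth divergence-free fields $Z_j$ such that
$$\|Z_j-(F_j-F_j')\|_{C^0}\leq1/j.$$
Let $\tau_s$ denote the shift of curves, $(\tau_s\gamma)(t):=\gamma(s+t)$.

\begin{lemma}\label{random curves}
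After passing to a subsequence, there are random curves $\gamma_j,\gamma:\RR\to M$, defined on a common probability space, such that:
\begin{enumerate}
\item The laws of $\gamma_j$ and $\gamma$ are shift-invariant, and $\gamma_j(t)$ and $\gamma(t)$ are uniformly distributed on $M$ for every $t$.
\item Almost surely, $\gamma_j$ is an integral curve of $Z_j$, and $\gamma$ is a Lipschitz curve with $\dot\gamma=Z(\gamma)$ almost everywhere.
\item Almost surely, $\gamma_j$, $m_j:=|F_j|\circ\gamma_j$, and $m_j':=|F_j'|\circ\gamma_j$ converge locally uniformly to $\gamma$ and to continuous functions $m,m'$, respectively.
\item Almost surely, $m(t)=|F|^*(\gamma(t))$ and $m'(t)=|F'|^*(\gamma(t))$ for almost every $t$, and for every rational $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma_j$ be the integral curve of $Z_j$ through a uniformly distributed point.
The flow of $Z_j$ preserves volume, so $\gamma_j$ satisfies (1).
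Approximating $|F_j|$ by smooth functions, we see that $m_j$ is almost surely locally absolutely continuous, with
$$\Expect|\dot m_j(t)|^{3/2}\leq C\big\|\dif|F_j|\big\|_{L^2}^{3/2}\|Z_j\|_{L^6}^{3/2}\leq C$$
by Proposition \ref{Sobolev}.
The same bound holds for $\dot m_j'$ and $\dot\gamma_j$, and $\Expect(m_j(0)+m_j'(0))\leq C$.
So the laws of $(\gamma_j,m_j,m_j')$ are tight for locally uniform convergence.
The theorems of Prokhorov and Skorokhod give (1) and (3).

If $f_j\to f$ in $L^1(M)$, then $\Expect|f_j(\gamma_j(t))-f(\gamma(t))|\to0$ boundedly in $t$, as we see by approximating $f$ with continuous functions.
By Corollary \ref{strong}, this applies to $|F_j|$, to $|F_j'|$, and to $Z_j\cdot\dif\chi$ for smooth $\chi$.
This gives (2) and (4).
\end{proof}

\subsection{Homology classes of returns}
After passing to a subsequence, we can write
$$\alpha_j=\sum_{i=1}^k\lambda_{j,i}\beta_i,\qquad\lambda_{j,i}>0,\qquad\frac{\lambda_{j,i+1}}{\lambda_{j,i}}\to0,\qquad\lambda_{j,i}^{1/p_j}\to b_i,$$
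for fixed classes $\beta_i\in H^1(M,\RR)$ and numbers $1\geq b_1\geq\dots\geq b_k\geq0$.
To do so, let $\beta_1$ be a limit of $\alpha_j/|\alpha_j|$, project $\alpha_j$ orthogonally to $\beta_1^\perp$, and repeat.
Then for every $g\in H_1(M,\RR)$ the limit
$$\sigma(g):=\lim_{j\to\infty}\sgn(\alpha_j(g))\,|\alpha_j(g)|^{1/p_j}$$
exists. It equals $\sgn(\beta_i(g))b_i$ for the first $i$ with $\beta_i(g)\neq0$, and it is $0$ if there is no such $i$.

Fix a countable basis $\mathcal B$ of small convex balls in $M$, and for $B\in\mathcal B$ let $\|B\|:=\max_{\overline B}|F|^*$.
If $s<t$ and $\gamma(s),\gamma(t)\in B$, let $g_{s,t}$ be the homology class of the loop obtained by closing up $\gamma|_{[s,t]}$ inside $B$.

\begin{proposition}\label{returns}
Almost surely, the following statements hold for all $b>0$.
\begin{enumerate}
\item If $\gamma(s),\gamma(t)\in B\in\mathcal B$, $\|B\|<b$, and $m'\leq b$ on $[s,t]$, then $\sigma(g_{s,t})>-b$.
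\item If in addition $m$ takes the value $b$ on $[s,t]$, then $\sigma(g_{s,t})\geq b$.
\item If $\gamma$ is nonconstant and $m'\leq m\equiv b$ on $\RR$, then there are a rational $s$ and a ball $B\in\mathcal B$ containing $\gamma(s)$, such that $\sigma(g_{s,t})\geq b$ whenever $t\geq s+1$ and $\gamma(t)\in B$.
\end{enumerate}
\end{proposition}
\begin{proof}
Lift the curves to $\tilde M$ so that at time $0$ they lie in a fixed open fundamental domain of full measure.
The lifts, which we denote by the same letters, still converge almost surely.
Moreover $\Expect f(\gamma_j(t))\leq\vol(M)^{-1}\int_{\tilde M}f$ for every $f\geq0$ on $\tilde M$.

\emph{Step 1: an integrable weight.}
For each lift $\tilde B$ of a ball in $\mathcal B$, let $c_j:=\sup_{\tilde B}u_j$ and
$$w_j:=\sgn(u_j-c_j)|u_j-c_j|^{1/p_j},\qquad e_j:=p_j^{-1}|w_j|^{1-p_j}|F_j|^{p_j}.$$
On $\{w_j\neq0\}$ we have $e_j=|\dif w_j||F_j|=\dif w_j\cdot F_j$.
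We set $e_j:=0$ where $F_j=0$, and $e_j:=\infty$ on the null set $\{w_j=0,F_j\neq0\}$.
By (\ref{oscillation estimate}), the functions $w_j$ are locally uniformly bounded.
Integrating by parts with $\sgn(w_j)(|w_j|-\eta)_+$ and letting $\eta\to0$, we get for every test function $\chi\geq0$
$$\int\chi e_j\leq\int|w_j||\dif\chi||F_j|\leq C(\tilde B,\chi).$$
Now apply Fatou's lemma to a weighted sum over the countably many $\tilde B$, over $T\in\ZZ_+$, and over a compact exhaustion of $\tilde M$.
Almost surely, there is a subsequence along which
\begin{equation}\label{weight bound}
\sup_j\int_{-T}^Te_j(\gamma_j(t))\dif t<\infty\qquad\text{for all }\tilde B\text{ and }T.
\end{equation}
We fix such a sample and subsequence. Since the conclusions involve only limiting objects, we may pass to further subsequences freely.
Write $y_j:=w_j\circ\gamma_j$, and abbreviate $e_j\circ\gamma_j$ to $e_j$.

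\emph{Step 2: one-way crossing.}
Suppose that $m'\leq b$ on a compact interval $I$.
Where $y_j\neq0$,
$$\dot y_j=\dif w_j\cdot Z_j\geq|\dif w_j|\,(m_j-m_j'-1/j).$$
If $m_j\leq|y_j|$, then $|\dif w_j|\leq1/p_j$. If $m_j>|y_j|\geq b/2$, then $|\dif w_j|\leq2e_j/b$.
So on $I\cap\{|y_j|\geq b/2\}$,
$$\dot y_j\geq-\frac2b\,e_j\,(b-|y_j|)_+-o(1)(1+e_j),$$
where $o(1)$ is uniform on $I$.
Using (\ref{weight bound}), we apply Gr\"onwall's inequality forward in time to $(b-y_j)_+$, and backward in time to $(b+y_j)_+$. It shows that if these quantities start at $o(1)$, then they remain $o(1)$, and in particular never reach $b/2$.
Thus for any times $s_j\leq t_j$ in $I$,
\begin{align}
y_j(s_j)\geq b-o(1)\quad&\Longrightarrow\quad y_j(t_j)\geq b-o(1),\label{forward}\\
y_j(t_j)\leq-b+o(1)\quad&\Longrightarrow\quad y_j(s_j)\leq-b+o(1).\label{backward}
\end{align}

\emph{Step 3: proof of (1) and (2).}
Let $\tilde B$ be the lift of $B$ which contains $\gamma(s)$.
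Then $\gamma(t)$ lies in the translate of $\tilde B$ by a deck transformation of class $g_{s,t}$. So for large $j$,
\begin{equation}\label{return bound}
u_j(\gamma_j(t))-c_j\leq\alpha_j(g_{s,t}),\qquad\text{and hence}\qquad\limsup_{j\to\infty}y_j(t)\leq\sigma(g_{s,t}).
\end{equation}
By (\ref{oscillation estimate}), $\limsup|y_j(s)|\leq\|B\|<b$.
If $\sigma(g_{s,t})\leq-b$, then (\ref{return bound}) contradicts (\ref{backward}). This proves (1).

Now suppose that $m$ takes the value $b$ on $[s,t]$.
We claim that $\max_{[s,t]}|y_j|\geq b-o(1)$.
Otherwise, along a subsequence, $|y_j|\leq b-2\varepsilon$ and $m_j\geq b-\varepsilon$ on a fixed subinterval. There $e_j\to\infty$ uniformly, contrary to (\ref{weight bound}).
Choose $t_j\in[s,t]$ with $|y_j(t_j)|\geq b-o(1)$.
By (\ref{backward}), $y_j(t_j)$ cannot be negative along a subsequence.
So (\ref{forward}) and (\ref{return bound}) give $\sigma(g_{s,t})\geq b$.

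\emph{Step 4: proof of (3).}
By Fubini's theorem and Lemma \ref{random curves}, we may assume that for almost every $t_0$, the point $x:=\gamma(t_0)$ is a Lebesgue point of $F$, $|F'(x)|\leq|F(x)|=b$, and $\dot\gamma(t_0)=Z(x)$.
Since $\gamma$ is nonconstant, we can choose such a $t_0$ with $Z(x)\neq0$. Then
$$2Z(x)\cdot F(x)=|F(x)|^2-|F'(x)|^2+|Z(x)|^2>0.$$
Take $r<1/3$ and balls $B^\pm$ about $\gamma(t_0\pm r)$ from Corollary \ref{separation}.
Choose a lift $\tilde B\subseteq B^-$ of a ball $B\in\mathcal B$, and a rational $s$ near $t_0-r$, such that $\gamma(s)\in\tilde B$.
For this $\tilde B$, the corollary gives $y_j(t_0+r)\geq b-o(1)$.
We conclude by (\ref{forward}) and (\ref{return bound}).
\end{proof}

\subsection{Proof of uniqueness}
Suppose that $Z\neq0$, so that the event $\mathcal N$ that $\gamma$ is nonconstant has positive probability. Let
$$h(\gamma):=\sup_{t\in\RR}\max(m(t),m'(t)),$$
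and let $a>0$ be the essential supremum of $h$ on $\mathcal N$.
Choose $a_0\in(0,a)$ so that none of the finitely many numbers $b_i,b_i'$ lies in $[a_0,a)$.
Let $\beta:H_1(M,\RR)\to\RR^\ell$ be the map whose components are the $\beta_i$ with $b_i\geq a$, and order $\RR^\ell$ lexicographically. Then
\begin{equation}\label{lex}
\beta(g)\geq0\iff\sigma(g)>-a,\qquad\qquad\beta(g)=0\iff|\sigma(g)|<a_0.
\end{equation}

For $B\in\mathcal B$, let $A_B$ be the set of nonconstant curves such that $\gamma(0)\in B$, and $\sigma(g_{0,n})>-a$ for every integer $n\geq1$ with $\gamma(n)\in B$.
By Proposition \ref{returns}(1), almost surely on $\mathcal N$,
\begin{equation}\label{low balls}
\gamma(s)\in B\text{ and }\|B\|<a\quad\Longrightarrow\quad\tau_s\gamma\in A_B.
\end{equation}
It follows that almost every nonconstant $\gamma$ has a rational shift in some $A_B$.
Indeed, if $m\not\equiv a$, we apply (\ref{low balls}) at a rational time $s$ with $|F|^*(\gamma(s))=m(s)<a$. If $m\equiv a$, we use Proposition \ref{returns}(3).

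\begin{lemma}\label{no drift}
Almost surely, for all $B\in\mathcal B$, rational $s$, and integers $n\geq1$ such that $\tau_s\gamma$ and $\tau_{s+n}\gamma$ belong to $A_B$, we have $|\sigma(g_{s,s+n})|<a_0$.
\end{lemma}
\begin{proof}
Let $\theta$ be a smooth closed $\RR^\ell$-valued $1$-form which represents $\beta$, and let $\xi(\gamma):=\int_{\gamma|_{[0,1]}}\theta$.
Its Birkhoff average $R$ under $\tau_1$ is invariant under every shift, and vanishes on constant curves.
Since $Z$ is exact,
$$\Expect R=\Expect\xi=\frac1{\vol(M)}\int_M\theta\wedge Z=0.$$
If $\phi$ is a primitive of $\theta$ on $B$, and $\gamma(0),\gamma(n)\in B$, then
$$\beta(g_{0,n})=\sum_{i=0}^{n-1}\xi(\tau_i\gamma)+\phi(\gamma(0))-\phi(\gamma(n)).$$
By (\ref{lex}), this is nonnegative on $A_B$.
So Lemma \ref{Kac} gives $R\geq0$ almost surely on each $A_B$, and therefore almost surely on $\mathcal N$.
Since $\Expect R=0$, we conclude that $R=0$ almost surely.
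By Lemma \ref{Kac} again, $\beta(g_{0,n})=0$ at the first return to $A_B$, and hence at every return.
The claim follows from (\ref{lex}) and shift-invariance.
\end{proof}

Now fix a nonconstant $\gamma$ with $b:=h(\gamma)\in(a_0,a]$, for which all of the above statements and their mirror statements hold.
By Poincar\'e recurrence, we may also assume the following: if $s$ is rational and $\tau_s\gamma$ belongs to one of the events $A_B$, $A_B'$, or $\{\gamma(0)\in B\}$, then so does $\tau_{s+n}\gamma$ for infinitely many positive and infinitely many negative integers $n$.
There are three cases.

\emph{Case 1: $m\equiv b$ or $m'\equiv b$.}
By symmetry, suppose that $m\equiv b$, and take $s$ and $B$ from Proposition \ref{returns}(3).
Then $\tau_s\gamma\in A_B$, so $\tau_{s+n}\gamma\in A_B$ for some $n\geq1$.
But $\sigma(g_{s,s+n})\geq b>a_0$, contrary to Lemma \ref{no drift}.

\emph{Case 2: $\max(m,m')\equiv b$, but $m\not\equiv b$ and $m'\not\equiv b$.}
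Then $m(t_*)=b$ for some $t_*$, and $m(s_0)<b$ for some rational $s_0$.
Choose $B\ni\gamma(s_0)$ with $\|B\|<b$, and times $s<t_*<t$ in $s_0+\ZZ$ at which $\gamma$ lies in $B$.
By (\ref{low balls}) and Lemma \ref{no drift}, $|\sigma(g_{s,t})|<a_0$. But Proposition \ref{returns}(2) gives $\sigma(g_{s,t})\geq b$.

\emph{Case 3: $\max(m,m')\not\equiv b$.}
Choose a rational $s_0$ and $B\ni\gamma(s_0)$ such that $\|B\|<b$ and $\|B\|'<b$.
There are times $s<t$ in $s_0+\ZZ$ at which $\gamma$ lies in $B$, so far apart that
$$b_*:=\max_{[s,t]}\max(m,m')>\max(a_0,\|B\|,\|B\|').$$
By symmetry, we may suppose that $m$ attains this maximum.
Then Proposition \ref{returns}(2) gives $\sigma(g_{s,t})\geq b_*>a_0$, contrary to (\ref{low balls}) and Lemma \ref{no drift}.

Every case is impossible, so $Z=0$ and Theorem \ref{tight theorem} is proved. \qed

\subsection{Counterexample for the conjugate classes}
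We now prove Theorem \ref{conjugate theorem}, using two degenerate necks which take turns carrying most of the energy.
Van Enter and Ruszel used a similar device to show that Gibbs measures need not converge at zero temperature \cite{vER07}.
It suffices to treat $d=2$: on the product with a flat torus of volume form $\dif z$, the form $F_p\wedge\dif z$ is $p$-tight.

Let $\eta$ be smooth, with $0\leq\eta\leq1$, $\eta=0$ on $[-1,1]$, and $\eta=1$ outside $(-2,2)$.
Put $r_k:=e^{-k^2}$ and $\varepsilon_k:=e^{-k^3}$ for $k\geq1$. For $i=1,2$, define
$$\phi_i(r):=\sum_{k\equiv i\bmod2}\varepsilon_k\eta(r/r_k),\qquad I_i(p):=2\pi\int_{-1}^1e^{(1-p)\phi_i(r)}\dif r.$$
The function $\phi_i$ is smooth and vanishes only at $0$, and $I_i(p)\geq c/p$ for some $c>0$.
Let $p_k:=1+1/\varepsilon_{k+1}$, and suppose that $k\not\equiv i \bmod 2$ and $k\geq2$.
Then $\phi_i\leq2\varepsilon_{k+1}$ on $\{|r|\leq r_{k-1}\}$, while $\phi_{3-i}\geq\varepsilon_k$ on $\{|r|\geq2r_k\}$.
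So along this sequence,
\begin{equation}\label{neck ratio}
\frac{I_{3-i}(p_k)}{I_i(p_k)}\leq C\,\frac{r_k+e^{-\varepsilon_k/\varepsilon_{k+1}}}{r_{k-1}}\to0.
\end{equation}

Let $M$ be a surface of genus $2$, with disjoint annuli $A_i=[-1,1]_r\times\Sph^1_\theta$ whose cores $N_i$ are independent in homology.
Choose a smooth closed $1$-form $G$ which equals $\dif\theta$ on each $A_i$.
Give $A_i$ the metric $\dif r^2+e^{2\phi_i(r)}\dif\theta^2$.
Extend it to a metric on $M$ which is so large that $|G|\leq\vartheta<1$ outside the annuli.
Then $G$ calibrates $N_i$, so $\rho:=[G]$ has $\Comass(\rho)=1$.

The period of $F_p$ on each circle $\{r\}\times\Sph^1\subset A_i$ is $2\pi$.
So Jensen's inequality and minimality give
$$\int_{A_i}|F_p|^p\geq I_i(p),\qquad\int_M|F_p|^p\leq\int_M|G|^p\leq I_1(p)+I_2(p)+C\vartheta^p.$$
Let $\hat\omega_p:=\omega_p/\int_M|F_p|^p$, so that $\int_M\hat\omega_p\wedge G=1$.
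A class with zero period on $N_i$ has a smooth representative $H$ which vanishes on $A_i$, and H\"older's inequality gives
$$\left|\int_M\hat\omega_p\wedge H\right|\leq C_H\frac{(I_{3-i}(p)+C\vartheta^p)^{1-1/p}}{I_i(p)}.$$
By (\ref{neck ratio}) and $I_i(p)\geq c/p$, this tends to $0$ along $p_k$ with $k\not\equiv i$.
So along that sequence, $\int_M\hat\omega_p\wedge H\to(2\pi)^{-1}\int_{N_i}H$ for every closed $H$.
The limits for $i=1$ and $i=2$ are linearly independent. \qed

\section{Lipschitz calibrations}\label{calibrations}
\subsection{Equivariant minimal graphs}
For a smooth closed $1$-form $\omega$ on $M$, let $W:=\sqrt{1+|\omega|^2}$, and let the \emph{flux} of $\omega$ be the $(d-1)$-form $G$ with $G^\flat=\omega/W$.
We call $\omega$ \emph{minimal} if $\dif G=0$.
This means that the graph of a primitive $u$ of $\omega$ is a minimal hypersurface in $\tilde M\times\RR$.
In that case the subgraph $\{(x,s):s<u(x)\}$ is a minimizer, because it is calibrated by the field $(G,-1/W)$.

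\begin{lemma}\label{existence of graphs}
For every $0<t<1$, there is a minimal form $\omega_t$ whose flux $G_t$ represents $t\rho$.
\end{lemma}
\begin{proof}
We first show that each class $\alpha\in H^1(M,\RR)$ contains a minimal form.
Fix a smooth $\omega_0\in\alpha$, and look for minimal forms $\lambda\omega_0+\dif v$, where $\lambda\in[0,1]$ and $v$ has mean zero.
The linearized operator is elliptic and in divergence form, so it is invertible on functions of mean zero.
Thus the set of $\lambda$ for which there is a solution is open, and it contains $0$.
To see that it is closed, it suffices by elliptic regularity and Theorem \ref{known}(4) to bound $\osc v$.

Give $M\times\RR$ the metric $g_M+(\dif s+\lambda\omega_0)^2$, which is locally isometric to the product metric and has uniformly bounded geometry.
The graph of $v$ is a closed connected minimal hypersurface for this metric.
By convexity, its area $\int_MW$ is at most $\int_M\sqrt{1+|\omega_0|^2}$.
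The monotonicity formula then bounds its diameter, and hence $\osc v$.

By convexity, the minimal form $\omega\in\alpha$ attains $\mathcal A(\alpha):=\inf\int_MW$, where the infimum is over $\alpha$.
The function $\mathcal A$ is convex and finite, hence continuous.
Since $\Comass(\rho)=1$,
$$\mathcal A(\alpha)-t\int_M\alpha\wedge\rho\geq(1-t)\int_M|\omega|\geq c(1-t)|\alpha|.$$
So the left-hand side attains its minimum at some class. Let $\omega_t$ be the minimal form in this class.
Then $\omega_t$ minimizes $\int_MW-t\int_M[\omega]\wedge\rho$ among all smooth closed forms.
The first variation says that $\int_M\theta\wedge G_t=t\int_M[\theta]\wedge\rho$ for every closed $\theta$, that is, $[G_t]=t\rho$.
\end{proof}

\begin{lemma}\label{graph duality}
For every calibration $F\in\rho$,
\begin{align}
\int_M\sqrt{1-|G_t|^2}&\geq\int_M\sqrt{1-|F|^2},\label{maximality}\\
\int_M(W_t-\omega_t\cdot F)&\leq\vol(M).\label{defect}
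\end{align}
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality,
$$\omega_t\cdot tF+\sqrt{1-|tF|^2}\leq W_t=\omega_t\cdot G_t+\sqrt{1-|G_t|^2}.$$
Since $tF$ and $G_t$ are cohomologous, integrating gives (\ref{maximality}). Also
$$\int_M\omega_t\cdot F=\frac1t\int_M\omega_t\cdot G_t\geq\int_M\omega_t\cdot G_t=\int_M(W_t-W_t^{-1}),$$
which gives (\ref{defect}).
\end{proof}

\subsection{Degeneration of graphs}
The next proposition is the heart of the matter.

\begin{proposition}\label{degeneration}
Let $\omega_j$ be minimal forms with fluxes $G_j$, and let $x_j\to x$ in $\tilde M$.
Suppose that $W_j(x_j)+|\nabla G_j(x_j)|\to\infty$.
Then, after passing to a subsequence, there is a minimizer $P\subset\tilde M$ with $x\in\partial P$ such that:
\begin{enumerate}
\item If $x$ is a regular point of $\partial P$, then $|\nabla G_j(x_j)|$ is bounded.
\item If each $\omega_j$ is one of the forms $\omega_t$ of Lemma \ref{existence of graphs}, then $P\in\mathcal P(\rho)$.
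\end{enumerate}
\end{proposition}
\begin{proof}
Let $u_j$ be the primitive of $\omega_j$ with $u_j(x_j)=0$, and let $\Sigma_j$ and $E_j$ be its graph and subgraph.
We may assume that $E_j$ converges to a minimizer $E\subset\tilde M\times\RR$.
If the $u_j$ were uniformly bounded near $x$, then Theorem \ref{known}(4) and elliptic regularity would bound $W_j(x_j)$ and $\nabla G_j(x_j)$.
So along a subsequence there are $y_j\to x$ with $u_j(y_j)\to+\infty$ or $u_j(y_j)\to-\infty$. We treat the first case, as the second is symmetric.

By the intermediate value theorem and Hausdorff convergence, $\{x\}\times[0,\infty)\subseteq\partial E$.
As $T\to\infty$, the translates $E-T\partial_s$ decrease to a set of the form $P\times\RR$.
This set is a minimizer, and therefore so is $P$.
Every one of the translates with $T\geq0$ has $(x,0)$ on its boundary, so $x\in\partial P$.
Since $P\times\RR\subseteq E$, Theorem \ref{known}(2) shows that $E=P\times\RR$ near $(x,0)$.

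Suppose that $x$ is a regular point of $\partial P$.
Then $\Sigma_j$ converges smoothly near $(x,0)$, so its second fundamental form $A_j$ is bounded there.
Let $\nu_j:=(-G_j,1/W_j)$ be the unit normal field of the vertical translates of $\Sigma_j$.
The positive function $\Theta_j:=\nu_j\cdot\partial_s$ solves the Jacobi equation
$$\Delta_{\Sigma_j}\Theta_j+(|A_j|^2+\Ric(\nu_j,\nu_j))\Theta_j=0.$$
By the Harnack inequality and interior estimates, $|\nabla^{\Sigma_j}\Theta_j|\leq C\Theta_j$ at $(x_j,0)$.
Decompose $\partial_s=\Theta_j\nu_j+V$, with $V$ tangent to $\Sigma_j$.
By symmetry of $A_j$ we have $\nabla_V\nu_j=\nabla^{\Sigma_j}\Theta_j$.
Since $\nabla_{\partial_s}\nu_j=0$, it follows that $\nabla_{\nu_j}\nu_j=-\nabla^{\Sigma_j}\log\Theta_j$.
Therefore, at $(x_j,0)$,
$$|\nabla G_j|^2\leq|\nabla\nu_j|^2=|A_j|^2+|\nabla^{\Sigma_j}\log\Theta_j|^2\leq C.$$
This proves (1).

For (2), let $F\in\rho$ be a calibration, regarded as a horizontal divergence-free field on $\tilde M\times\RR$.
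For a set $E'$ of locally finite perimeter, consider the nonnegative measure $\mu_{E'}:=|\dif1_{E'}|-\dif1_{E'}\cdot F$, which is lower semicontinuous in $E'$.
For every small ball $B\subset\tilde M$, (\ref{defect}) gives
$$\mu_{E_j}(B\times\RR)=\int_B(W_j-\omega_j\cdot F)\leq\vol(M).$$
So $\mu_E(B\times\RR)$ is finite, and $\mu_{E-T\partial_s}\to0$ on compact sets as $T\to\infty$.
Thus $\mu_{P\times\RR}=0$, which means that $F$ calibrates $P$.
\end{proof}

\subsection{The singular set}
The family $\mathcal P(\rho)$ is invariant under deck transformations and compact in $L^1_\loc$.
So by Theorem \ref{known}(1), $\Lambda(\rho)$ and $S(\rho)$ are closed, and $S(\rho)$ is empty if $d\leq7$.
By Lemma \ref{no crossing}, all sets $P\in\mathcal P(\rho)$ with $x\in\partial P$ agree near $x$.
In particular the density $\theta(x)$ of $\partial P$ at $x$ is a well-defined upper semicontinuous function on $\Lambda(\rho)$.

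\begin{proposition}\label{dimension}
If $d\geq8$, then $\dim S(\rho)\leq d-8$.
\end{proposition}
\begin{proof}
Suppose that $d-8<s<\dim S(\rho)$.
By Frostman's lemma and Lusin's theorem, there is a compact $K\subseteq S(\rho)$ with $\mathcal H^s(K)>0$ on which $\theta$ is continuous.
Choose $x\in K$ and $r_i\to0$ such that $\mathcal H^s_\infty(K\cap B(x,r_i))\geq cr_i^s$; see \cite[\S3]{Sim83}.
Fix a calibration $F\in\rho$, and rescale by $1/r_i$ about a lift of $x$.
Along a subsequence, $K$ converges to a closed set $K_\infty\subseteq\RR^d$ with $\mathcal H^s_\infty(K_\infty)>0$, and $F$ converges weakly to a closed form $F_\infty$ with $|F_\infty|\leq1$.
A set in $\mathcal P(\rho)$ with $x$ on its boundary converges to a singular minimizing cone $C$, which has density $\theta(x)$ and is calibrated by $F_\infty$.

Each $y\in K_\infty$ is a limit of rescaled points $x_i\in K$, and $x_i\in\partial P_i$ for some $P_i\in\mathcal P(\rho)$.
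The rescalings of $P_i$ subconverge to a set $Q$ calibrated by $F_\infty$, whose boundary has density at least $\lim\theta(x_i)=\theta(x)$ at $y$.
By Lemma \ref{no crossing}, $\partial Q$ does not cross $\partial C$.
So by Theorem \ref{known}(3), $y$ lies in the spine of $C$.
Thus $K_\infty$ is contained in a subspace of dimension at most $d-8<s$, a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{Lipschitz theorem} and \ref{all dimensions}}
We have just proved Theorem \ref{all dimensions}(4).
By Proposition \ref{degeneration}, $W_t$ is bounded on compact subsets of $M\setminus\Lambda(\rho)$, and $\nabla G_t$ is bounded on compact subsets of $M\setminus S(\rho)$, uniformly in $t$.
So along a sequence $t\to1$, $G_t$ converges locally uniformly on $M\setminus S(\rho)$ to a locally Lipschitz form $G$.
Since $|G_t|<1$ and $S(\rho)$ is null, $G$ is a closed form on $M$, it represents $\rho$, and $|G|\leq1$.
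By (\ref{maximality}), $G$ maximizes $\int_M\sqrt{1-|G|^2}$ among the calibrations in $\rho$, and the maximizer is unique by strict concavity.

On $M\setminus\Lambda(\rho)$, the bound on $W_t$ shows that $|G|<1$, and by elliptic regularity that $G$ is smooth.
On $\Lambda(\rho)$ we have $|G|^*=1$, because $G$ calibrates every $P\in\mathcal P(\rho)$.
If $x\in\partial P$ is a Lebesgue point of a calibration in $\rho$, then Lemma \ref{blowup}, with $v=1_P$, shows that the tangent cone at $x$ is a half-space. So $x$ is regular.
This proves Theorem \ref{all dimensions}.

Now let $d\leq7$. Every minimizer in $\tilde M$ is then smooth.
So by Proposition \ref{degeneration}(1), $\|\nabla G\|_{C^0}$ is bounded over the fluxes of all minimal forms on $M$, which gives a Lipschitz bound independent of $\rho$.
Each component of each $\partial P$ projects to a complete hypersurface calibrated by every calibration in $\rho$, so $\Lambda(\rho)\subseteq\supp\lambda_\rho$.
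Conversely, $G$ calibrates the leaves of $\lambda_\rho$, so $\supp\lambda_\rho\subseteq\{|G|=1\}=\Lambda(\rho)$.
This proves Theorem \ref{Lipschitz theorem}. \qed

\subsection{Sharpness}\label{examples}
Our first example is a version of the pendulum at its critical energy, which is the standard example in weak KAM theory.

\begin{example}\label{not C1}
Let $M:=(\RR/2\pi\ZZ)^d$, with coordinates $x,y,z_1,\dots,z_{d-2}$ and the metric
$$\dif x^2+f(x)^2\dif y^2+\sum_i\dif z_i^2,\qquad f(x)^{-2}:=1-\tfrac12\sin^2x.$$
Write $\dif z:=\dif z_1\wedge\dots\wedge\dif z_{d-2}$. The closed form
$$G:=\left(\dif y+\frac{|\sin x|}{\sqrt2}\dif x\right)\wedge\dif z$$
has $|G|\equiv1$ and calibrates $\{x=0\}$, so $\Comass([G])=1$.
Let $F$ be a calibration in $[G]$, and let $\overline F$ be its average under translations in $y$ and $z$.
The coefficient of $\dif y\wedge\dif z$ in $\overline F$ is $1$.
So the coefficient of $\dif x\wedge\dif z$ is at most $|\sin x|/\sqrt2$, and its integral is prescribed by the class.
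This forces $\overline F=G$. Since $|G|\equiv1$, strict convexity of the unit ball gives $F=G$.
Thus the only calibration in $[G]$ is not $C^1$, even though the metric is analytic.
\end{example}

\begin{example}\label{singular example}
Smale constructed a closed oriented $8$-manifold with a homologically area-minimizing hypersurface $T$ which has isolated singularities \cite{Sma99}.
In codimension $1$, such a hypersurface also minimizes mass in its real homology class \cite{Fed74}.
So there is a class $\rho$ with $\Comass(\rho)=1$, all of whose calibrations calibrate $T$.
On the universal cover $T=\dif v$ for an integer-valued function $v$, and by the coarea formula the superlevel sets of $v$ belong to $\mathcal P(\rho)$.
Hence $S(\rho)\neq\emptyset$.
Taking products with flat tori, we obtain classes with $\dim S(\rho)=d-8$ for every $d\geq8$.
\end{example}

\begin{example}\label{tight not Lipschitz}
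Let $M$ be the surface of Example \ref{not C1}, with $d=2$.
Fix $b\in(1/\sqrt2,1)$, let $h^b:=\sqrt{(b^2-f^{-2})_+}$, and let $\rho:=[\dif y+h^b\dif x]$.
By symmetry, $F_p=\dif y+h_p(x)\dif x$, and the $p$-tight equation says that
$$f\,(f^{-2}+h_p^2)^{(p-2)/2}h_p=\kappa_p$$
is a positive constant.
Along a sequence with $\kappa_p^{1/p}\to b'$, we get $h_p\to h^{b'}$, and the cohomology class forces $b'=b$.
So the tight form is $\dif y+h^b\dif x$, which is H\"older continuous with exponent $1/2$ and no better.
\end{example}

\appendix
\section{Ergodic theory}\label{appendix}
Order $\RR^\ell$ lexicographically.
If an integrable $\RR^\ell$-valued function is nonnegative almost everywhere, then its integral is nonnegative, and is zero only if the function vanishes almost everywhere. One sees this by examining the coordinates in order.

\begin{lemma}\label{Kac}
Let $\tau$ be an invertible measure-preserving transformation of a probability space, and let $\xi$ be a bounded $\RR^\ell$-valued function with Birkhoff average $R$.
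Let $A$ be an event with first return time $n_A$, and let $\phi:A\to\RR^\ell$ be bounded and measurable.
Suppose that almost surely on $A$,
$$\eta:=\sum_{i=0}^{n_A-1}\xi\circ\tau^i+\phi-\phi\circ\tau^{n_A}\geq0.$$
Then $R\geq0$ almost surely on $A$. If $R=0$ almost surely, then $\eta=0$ almost surely on $A$.
\end{lemma}
\begin{proof}
Let $\hat A:=\bigcup_{n\in\ZZ}\tau^nA$, and let $I$ be an invariant event.
The first return map preserves the measure on $A\cap I$, so the terms involving $\phi$ integrate to zero there.
The sets $\tau^i(A\cap I\cap\{n_A>i\})$, for $i\geq0$, partition $\hat A\cap I$ up to a null set. This gives Kac's formula
$$\int_{A\cap I}\eta\dif\Prob=\int_{\hat A\cap I}\xi\dif\Prob=\int_{\hat A\cap I}R\dif\Prob.$$
Taking $I=\{R<0\}$ proves the first claim, and taking $I$ to be the whole space proves the second.
\end{proof}

\begin{thebibliography}{Bac24b}
\bibitem[AB06]{AB06} F. Auer and V. Bangert. Differentiability of the stable norm in codimension one. \emph{Amer. J. Math.} 128 (2006), 215--238.
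\bibitem[Amb04]{Amb04} L. Ambrosio. Transport equation and Cauchy problem for $BV$ vector fields. \emph{Invent. Math.} 158 (2004), 227--260.
\bibitem[Anz83]{Anz83} G. Anzellotti. Pairings between measures and bounded functions and compensated compactness. \emph{Ann. Mat. Pura Appl.} 135 (1983), 293--318.
\bibitem[Bac24a]{Bac24a} A. Backus. An $\infty$-Laplacian for differential forms, and calibrated laminations. arXiv:2404.02215.
\bibitem[Bac24b]{Bac24b} A. Backus. The canonical lamination calibrated by a cohomology class. arXiv:2412.00255.
\bibitem[BC17]{BC17} V. Bangert and X. Cui. Calibrations and laminations. \emph{Math. Proc. Cambridge Philos. Soc.} 162 (2017), 151--171.
\bibitem[Ber07]{Ber07} P. Bernard. Existence of $C^{1,1}$ critical sub-solutions of the Hamilton--Jacobi equation on compact manifolds. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 40 (2007), 445--452.
\bibitem[CEG01]{CEG01} M. G. Crandall, L. C. Evans, and R. F. Gariepy. Optimal Lipschitz extensions and the infinity Laplacian. \emph{Calc. Var. Partial Differential Equations} 13 (2001), 123--139.
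\bibitem[CMS23]{CMS23} O. Chodosh, C. Mantoulidis, and F. Schulze. Generic regularity for minimizing hypersurfaces in dimensions 9 and 10. arXiv:2302.02253.
\bibitem[CMS24]{CMS24} O. Chodosh, C. Mantoulidis, and F. Schulze. Improved generic regularity of codimension-1 minimizing integral currents. \emph{Ars Inven. Anal.} (2024), Paper No. 3.
\bibitem[DU20]{DU20} G. Daskalopoulos and K. Uhlenbeck. Transverse measures and best Lipschitz and least gradient maps. arXiv:2010.06551.
\bibitem[Fed74]{Fed74} H. Federer. Real flat chains, cochains and variational problems. \emph{Indiana Univ. Math. J.} 24 (1974), 351--407.
\bibitem[FS04]{FS04} A. Fathi and A. Siconolfi. Existence of $C^1$ critical subsolutions of the Hamilton--Jacobi equation. \emph{Invent. Math.} 155 (2004), 363--388.
\bibitem[Giu84]{Giu84} E. Giusti. \emph{Minimal Surfaces and Functions of Bounded Variation}. Birkh\"auser, 1984.
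\bibitem[GK17]{GK17} F. Gu\'eritaud and F. Kassel. Maximally stretched laminations on geometrically finite hyperbolic manifolds. \emph{Geom. Topol.} 21 (2017), 693--840.
\bibitem[Jen93]{Jen93} R. Jensen. Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient. \emph{Arch. Rational Mech. Anal.} 123 (1993), 51--74.
\bibitem[JS66]{JS66} H. Jenkins and J. Serrin. Variational problems of minimal surface type II. \emph{Arch. Rational Mech. Anal.} 21 (1966), 321--342.
\bibitem[KZZ19]{KZZ19} H. Koch, Y. R.-Y. Zhang, and Y. Zhou. An asymptotic sharp Sobolev regularity for planar infinity harmonic functions. \emph{J. Math. Pures Appl.} 132 (2019), 457--482.
\bibitem[Mir77]{Mir77} M. Miranda. Superficie minime illimitate. \emph{Ann. Scuola Norm. Sup. Pisa} 4 (1977), 313--322.
\bibitem[Mos07]{Mos07} R. Moser. The inverse mean curvature flow and $p$-harmonic functions. \emph{J. Eur. Math. Soc.} 9 (2007), 77--83.
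\bibitem[Sim83]{Sim83} L. Simon. \emph{Lectures on Geometric Measure Theory}. Australian National University, 1983.
\bibitem[Sim87]{Sim87} L. Simon. A strict maximum principle for area minimizing hypersurfaces. \emph{J. Differential Geom.} 26 (1987), 327--335.
\bibitem[Sma99]{Sma99} N. Smale. Singular homologically area minimizing surfaces of codimension one in Riemannian manifolds. \emph{Invent. Math.} 135 (1999), 145--183.
\bibitem[Smi93]{Smi93} S. K. Smirnov. Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows. \emph{Algebra i Analiz} 5 (1993), 206--238.
\bibitem[Sol86]{Sol86} B. Solomon. On foliations of $\RR^{n+1}$ by minimal hypersurfaces. \emph{Comment. Math. Helv.} 61 (1986), 67--83.
\bibitem[Spr07]{Spr07} J. Spruck. Interior gradient estimates and existence theorems for constant mean curvature graphs in $M^n\times\RR$. \emph{Pure Appl. Math. Q.} 3 (2007), 785--800.
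\bibitem[SS12]{SS12} S. Sheffield and C. K. Smart. Vector-valued optimal Lipschitz extensions. \emph{Comm. Pure Appl. Math.} 65 (2012), 128--154.
\bibitem[Tol84]{Tol84} P. Tolksdorf. Regularity for a more general class of quasilinear elliptic equations. \emph{J. Differential Equations} 51 (1984), 126--150.
\bibitem[vER07]{vER07} A. C. D. van Enter and W. M. Ruszel. Chaotic temperature dependence at zero temperature. \emph{J. Stat. Phys.} 127 (2007), 567--573.
\bibitem[Xu26]{Xu26} K. Xu. Infinity-harmonic functions and inverse mean curvature flow clusters. arXiv:2607.06698.
\bibitem[Zha25]{Zha25} Y. Zhang. Detect duality obstruction of calibrations in smooth category. arXiv:2512.04789.
\end{thebibliography}

\end{document}
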